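\documentclass[12pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\newtheorem{theox}{Theorem}
\renewcommand{\thetheox}{\Alph{theox}}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{subsection}

\title{The diameter of the spectral norm over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
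We prove that the spectral norm over $\Z$ is unbounded for every closed strongly semipositive symplectic manifold of dimension at least four, and bounded for the two-sphere. In particular, Hofer's metric has infinite diameter for all closed symplectic four-manifolds and all closed monotone manifolds. The unboundedness comes from an approximation theorem: one Hamiltonian can be spectrally close to arbitrarily prescribed, different Hamiltonians in different characteristics. We also determine all coefficient rings over which the spectral norm of $\C P^n$ is bounded.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n>0$. A long-standing conjecture asserts that $\Ham(M,\omega)$ has infinite diameter in Hofer's metric \cite[Problem 20]{MS17}. It is known for surfaces \cite{LM,Pol}, for aspherical manifolds \cite{Ost}, and under various assumptions on the quantum homology or the dynamics of $M$; see \cite{EP,McD,Ush13} and the list in \cite{JK}. The Hofer norm is bounded below by the \emph{spectral norm} \cite{Vit92,Sch,Oh05}
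\[
\gamma_R(\phi)=\inf_{\phi_H=\phi}\gamma_R(H),\qquad \gamma_R(H)=c_R(H)+c_R(\ol H),
\]
where $c_R(H)$ is the spectral invariant of the class $[M]$ over a ring $R$.

Over a field, the spectral norm of $\C P^n$ is bounded \cite{EP}. Kawamoto and Shelukhin \cite{KaS} discovered that $\gamma_\Z$ is unbounded for $\C P^n$ when $n\geq2$, as is $\gamma_{\Z/14}$ for $\C P^2$. They used two disjoint Lagrangians whose Floer homologies are non-zero in different characteristics. Jo and Kang \cite{JK} then found infinite-dimensional quasi-flats for $\gamma_\Z$ and for Hofer's metric on a list of Fano manifolds, including these projective spaces, Grassmannians and many complete intersections. They suggested that $\gamma_\Z$ might be unbounded for every closed symplectic manifold, and noted that the case of $\C P^1$ seemed to be open.

We settle this question in the classical setting of integral Floer theory \cite{MS12,Sei}. \emph{Throughout, $M$ is assumed to be strongly semipositive}: no class $A\in\pi_2(M)$ satisfies
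\[
\omega(A)>0\quad\text{and}\quad 2-n\leq c_1(A)<0.
\]
This holds if $\dim M\leq4$, if $M$ is monotone, or if one of $\omega$ and $c_1$ vanishes on $\pi_2(M)$. We do not treat manifolds outside this class; see Section \ref{general}.

\subsection{Spectral norm over $\Z$}\label{over Z}

Write $\Z^{\infty}$ for the group of finitely supported integer sequences, with the supremum norm.

\begin{theox}\label{main}
If $\dim M\geq4$, then
\[
\sup_{\phi\in\Ham(M,\omega)}\gamma_\Z(\phi)=+\infty .
\]
More precisely, there is a map $\Psi\colon\Z^\infty\to\Ham(M,\omega)$ with
\[
\tfrac12\|m-m'\|\leq\gamma_\Z\big(\Psi(m)^{-1}\Psi(m')\big)\leq3\|m-m'\|,
\]
whose restriction to each $\Z^r$ is also bi-Lipschitz for Hofer's metric.
\end{theox}

The assumption on the dimension cannot be removed.

\begin{theox}\label{sphere}
On the two-sphere of area $1$, every Hamiltonian $H$ satisfies $\gamma_\Z(H)\leq1$.
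\end{theox}

The Hofer diameter of the sphere is infinite \cite{Pol}, and the spectral norm of a surface of positive genus is unbounded already over a field \cite{Ush13,KiS}. We therefore obtain the following.

\begin{corol}
For every closed strongly semipositive $M$, the group $\Ham(M,\omega)$ has infinite Hofer diameter. The norm $\gamma_\Z$ is bounded if and only if $M$ is a two-sphere.
\end{corol}

\begin{remark}
The space $\Z^\infty$ is a net in the Banach space $c_0$. By Aharoni's theorem \cite{Ah}, when $\dim M\geq 4$ every separable metric space thus embeds quasi-isometrically in $(\Ham(M,\omega),\gamma_\Z)$. For Hofer's metric we obtain quasi-flats of every finite dimension, whereas those of \cite{JK}, on the manifolds considered there, are infinite-dimensional.
\end{remark}

\subsection{Independence of characteristics}\label{independence}

Put $\F_0=\Q$, and measure the distance between two Hamiltonians over $R$ by
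\[
d_R(F,G)=\max\{c_R(\ol G\#F),\,c_R(\ol F\#G)\}.
\]
This dominates both $\frac12\gamma_R(\phi_F^{-1}\phi_G)$ and $|c_R(F)-c_R(G)|$. The next result resembles weak approximation for the absolute values of a field.

\begin{theox}\label{approx}
Let $\dim M\geq4$. Let $p_1,\dots,p_r$ be distinct, each a prime or zero, and let $F_1,\dots,F_r$ be any Hamiltonians. For every $\eta>0$ there is a Hamiltonian $H$ with
\[
d_{\F_{p_i}}(H,F_i)\leq\eta\qquad(i=1,\dots,r).
\]
\end{theox}

The construction is local. We start from a function of five variables whose min-max value depends on the characteristic. It is a sum of functions of two variables, so it fits into the generating function of a composition of shears of $\R^4$. A long composition of this kind is spectrally close to a \emph{constant} Hamiltonian, and the value of the constant depends on the characteristic. We shrink this periodic model, implant it in Darboux balls, and use a partition of unity.

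\begin{remark}
The idea of comparing two characteristics through $\Z$ is due to \cite{KaS}. That finite-dimensional min-max values can depend on the coefficients is explained in \cite{Wei}. Our use of rapidly oscillating Hamiltonians is inspired by Viterbo's homogenization \cite{Vit23}, and the aim of inverting one prime by a geometric construction by Lazarev--Sylvan \cite{LS}. We use no results from these last three papers.
\end{remark}

\subsection{Application: complex projective spaces}\label{projective}

Normalize $\C P^n$ so that a line has area $1$. For $p$ a prime or zero, let $\zeta_p(H)=\lim_{j\to\infty}c_{\F_p}(H^{\#j})/j$ be the Entov--Polterovich quasimorphism \cite{EP}.

\begin{theox}\label{CPn}
Consider $\C P^n$ with $n\geq2$.
\begin{enumerate}
\item The norm $\gamma_R$ is bounded if and only if $R$ is an algebra over $\Q$ or over $\Z/p^e$ for some prime power $p^e$.
\item If $m\geq2$ has exactly $r$ distinct prime divisors, then $(\Ham(\C P^n),\gamma_{\Z/m})$ is quasi-isometric to $\R^{r-1}$.
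\item The quasimorphisms $\zeta_p-\zeta_0$, for $p$ prime, descend to $\Ham(\C P^n)$ and are linearly independent.
\end{enumerate}
\end{theox}

For $n=1$, Theorem \ref{sphere} gives $\gamma_R\leq1$ for every $R$. Part 3 answers two questions of \cite{KaS}: we have $\zeta_0\neq\zeta_7$ on $\C P^2$ and $\zeta_2\neq\zeta_5$ on $\C P^3$.

\section{Preliminaries}

\subsection{Conventions and notation}

\begin{itemize}
\item Rings are commutative, unital and non-zero.
\item Hamiltonians are not normalized. The Hamiltonians $F\#G$ and $\ol F$ generate $\phi_F^t\phi_G^t$ and $(\phi_F^t)^{-1}$.
\item In Darboux coordinates $(x,\xi)$, Hamilton's equations are $\dot x=\partial_\xi H$, $\dot\xi=-\partial_xH$, and the action is $\int H\,dt-\xi\,dx$.
\end{itemize}

\subsection{Spectral invariant theory}

We use the following standard properties; see \cite[Chapter 12]{MS12} and \cite{Oh05,Ush08,Sei}.
\begin{enumerate}
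\item[(S1)] $c_R(0)=0$ and $c_R(F)-c_R(G)\leq\int_0^1\max(F_t-G_t)\,dt$.
\item[(S2)] $c_R(F\#G)\leq c_R(F)+c_R(G)$.
\item[(S3)] $c_R(H)$ depends only on the mean of $H$ and its class in $\wt\Ham(M,\omega)$, and is invariant under conjugation.
\item[(S4)] A homomorphism $R\to R'$ gives $c_{R'}\leq c_R$ \cite{KaS}, with equality for a field extension.
\item[(S5)] If $\phi_\Gamma=\id$, there are a homogeneous invertible class $\mathfrak s\in QH(M;\Z)$ and $t\in\R$, given by Seidel's construction, such that $c_R(\Gamma)=\val_R(\mathfrak s)+t$ for all $R$. Here $\val_R(\mathfrak s)$ is the highest action of a term of $\mathfrak s$ whose coefficient is non-zero in $H_*(M;R)$.
\end{enumerate}

Put $\Delta_R(F,G)=c_R(\ol G\#F)$. By (S1)--(S3), $\Delta_R$ satisfies the triangle inequality, and
\begin{equation}\label{Delta}
\begin{gathered}
\Delta_R(F,G)\leq\max|F-G|,\qquad \Delta_R(\ol F,\ol G)=\Delta_R(G,F),\\
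\Delta_R(F_1\#F_2,G_1\#G_2)\leq\Delta_R(F_1,G_1)+\Delta_R(F_2,G_2).
\end{gathered}
\end{equation}
We also have
\begin{equation}\label{localize}
c_\Z(H)=\sup_{p\text{ prime}}c_{\Z_{(p)}}(H).
\end{equation}
Indeed, for non-degenerate $H$, the class $[M]$ comes from action less than $\tau$ exactly when it vanishes in the homology of the quotient complex $CF(H)/CF^{<\tau}(H)$. Chains of this quotient are finite sums, so its homology commutes with localization. An element that vanishes in every localization is zero.

\subsection{Generating functions}

Write a symplectomorphism $\phi$ of $\R^{2n}$ as $(x,\xi)\mapsto(X,\Xi)$. We identify $\ol{\R^{2n}}\times\R^{2n}$ with $T^*\R^{2n}$ by
\begin{equation}\label{chart}
(x,\xi,X,\Xi)\longmapsto\text{the covector }(\xi-\Xi,\,X-x)\text{ at }z=(x,\Xi).
\end{equation}
A function $S(z,y)$ on $\R^{2n}\times\R^N$ \emph{generates} $\phi$ if $\partial_yS$ is transverse to zero and the formulas
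\[
\xi=\Xi+\partial_xS,\qquad X=x+\partial_\Xi S
\]
map $\{\partial_yS=0\}$ diffeomorphically onto the graph of $\phi$. If $S_s$ generates $\phi_s$, then the isotopy $\phi_s$ has the Hamiltonian given by the Hamilton--Jacobi formula
\begin{equation}\label{HJ}
H_s(X,\Xi)=\partial_sS_s(z,y).
\end{equation}

A function $S$ on $M\times\R^N$ is \emph{quadratic at infinity} if $S-Q$ and its differential are bounded for some non-degenerate quadratic form $Q(y)$. If $Q$ has index $i$, then
\[
H_{2n+i}(M\times\R^N,\{S\leq-T\};R)\cong R\qquad\text{for large }T.
\]
Let $c_R(S)$ be the infimum of those $\tau$ for which $\{S\leq\tau\}$ carries a generator of this module \cite{Vit92}.

\begin{theo}[{\cite{MO,Mil}, \cite[Theorem 2.1]{Vit96}}]\label{comparison}
Let $K$ be a compactly supported Hamiltonian on $T^*M$, and let $\ell_R(K)$ be the spectral invariant of the unit in the Floer homology of the zero section. Let $S$ be a generating function quadratic at infinity for the time-one image of the zero section, normalized by the action of $K$. Then $\ell_R(K)=c_R(S)$.
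\end{theo}

The cited works give a level-preserving isomorphism between Floer homology and the homology of the sublevel sets of $S$. It is made of continuation maps and an identification with the Morse complex, so it applies to any coefficient ring. Orientations are chosen so that the Floer complex of a small Morse function is its Morse complex.

\section{Proofs}

In Sections \ref{five}--\ref{proof approx} we assume $n\geq2$ and fix a prime $p$. We treat four cases in parallel:
\begin{equation}\label{cases}
(\eps,R,\nu)=(+,\Z,1),\quad(+,\Z[1/p],0),\quad(-,\Z,0),\quad(-,\F_p,1).\tag{$*$}
\end{equation}

\subsection{A function of five variables}\label{five}

Use coordinates $y_0,\dots,y_4$ on $\R^5$. Put $I_+=\{0,3,4\}$ and $I_-=\{1,2\}$, and let $X_\eps=\R^5/\Z^{I_\eps}$. This space retracts onto a torus, whose class we call the fundamental class of $X_\eps$.

\begin{lemma}\label{star}
There are smooth $\Z^2$-periodic functions $h_1,\dots,h_4$ such that
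\[
G(y)=\sum_{j=1}^4h_j(y_0,y_j)
\]
has the following property. In each case of \eqref{cases}, the subset $\{\eps(G-\nu)\leq0\}$ of $X_\eps$ contains a cycle over $R$ representing the fundamental class.
\end{lemma}

\begin{proof}
Write $t=y_0$ and $u=(y_1,\dots,y_4)$, and view $u$ in $T^4=T^2\times T^2$.

\emph{Step 1: a cycle and a cocycle.} Let $D$ be a disc in the first factor. In $D\times T^2$, join $p$ parallel tori $\{\mathrm{pt}\}\times T^2$ by tubes respecting their orientations. This gives a connected oriented embedded surface $\Sigma$ of degree $p$ over the second factor. Let $U\subset D\times T^2$ be a closed tubular neighborhood of $\Sigma$. Divide $T^4$ into cubes of side $1/q$, with $q$ so large that the union $Y$ of the closed cubes meeting $\Sigma$ lies in $U$. Then $Y$ carries a cellular $2$-cycle $z$ homologous to $\Sigma$. It lifts to a cycle in $\R^2\times T^2$ representing $p[T^2]$.

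Denote preimages in $T^2\times\R^2$ by tildes. The surface $\wt\Sigma$ is connected and maps properly to $\R^2$ with degree $p$. So the generator of $H^2_c(\R^2)$ pulls back to $p$ times a generator of $H^2_c(\wt U)\cong H^2_c(\wt\Sigma)\cong\Z$. In particular its pull-back to $\wt Y$ is divisible by $p$. Its pull-back to $T^2\times\R^2$ is therefore represented by a finitely supported cellular cocycle $\alpha$ with
\[
\alpha(\sigma)\in p\Z\quad\text{for all $2$-cells }\sigma\subset\wt Y.
\]
If $\sigma^*$ denotes the dual cell, the cycle $\sum\alpha(\sigma)\sigma^*$ represents $\pm[T^2\times\mathrm{pt}]$.

\emph{Step 2: the function.} For a $2$-cell $\sigma$ of $T^4$, put $w(\sigma)=0$ if $\sigma\subset Y$, and $w(\sigma)=1$ otherwise. For $c\in\frac1{2q}\Z/\Z$, choose a smooth function $\beta_c\colon\R/\Z\to[0,1]$ equal to $1$ near $c$ and to $0$ near the other points of $\frac1{2q}\Z/\Z$. If $\sigma$ has center $(c_1,\dots,c_4)$, put
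\[
\beta_\sigma(u)=\sum_{j=1}^4\beta_{c_j}(y_j)-3.
\]
Then $-3\leq\beta_\sigma\leq1$. Also $\beta_\sigma=1$ near the center of $\sigma$, and $\beta_\sigma\leq0$ near the center of every other cell. Choose smooth functions $\rho_\sigma\colon\R/\Z\to[0,1]$ with disjoint supports, and points $t_\sigma\in[0,1)$ with $\rho_\sigma(t_\sigma)=1$. Define
\[
f(u)=\sum_{j=1}^4\sin^2(\pi qy_j),\qquad
G(t,u)=A\,(f(u)-2)+\sum_\sigma w(\sigma)\rho_\sigma(t)\beta_\sigma(u).
\]
This function has the required form, and its last sum lies in $[-3,1]$.

We have $f\leq2$ on each $2$-cell $\sigma$ and $f\geq2$ on $\sigma^*$, with equality only at the common center. Moreover $f\geq3$ on $\partial\sigma^*$. Near the center of $\sigma$, the last sum in $G$ is at most $w(\sigma)$ for all $t$, and equals $w(\sigma)$ for $t=t_\sigma$. Away from the centers the first term dominates when $A$ is large. Hence, for large $A$,
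\begin{equation}\label{three}
G\leq w(\sigma)\text{ on }\R\times\sigma,\qquad
G\geq w(\sigma)\text{ on }\{t_\sigma\}\times\sigma^*,\qquad
G\geq1\text{ on }\R\times\partial\sigma^*.
\end{equation}

\emph{Step 3: the four cycles.} In $X_+=S^1\times\R^2\times T^2$, the cycle $S^1\times\{0\}\times T^2$ lies in $\{G\leq1\}$, and $\frac1p\,S^1\times z$ lies in $\{G\leq0\}$. In $X_-=\R\times T^2\times\R^2$, consider
\[
\sum_\sigma\alpha(\sigma)\big(\{t_\sigma\}\times\sigma^*-[0,t_\sigma]\times\partial\sigma^*\big).
\]
Its boundary is $\{0\}\times\partial\sum\alpha(\sigma)\sigma^*=0$, and it represents the fundamental class up to sign. By \eqref{three} it lies in $\{G\geq0\}$. The terms with $w(\sigma)=0$ vanish modulo $p$, so its reduction lies in $\{G\geq1\}$.
\end{proof}

\subsection{The periodic model}

\begin{lemma}\label{periodic}
There is a constant $C>0$, depending only on $p$, with the following property. For every $k\geq1$ and $N=5k$, there are
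\begin{itemize}
\item a quadratic form $Q$ on $\R^N=V_+\oplus V_-$ such that $\eps Q$ is negative definite on $V_\eps$,
\item a smooth $\Z^{2n+N}$-periodic function $\Phi(z,y)$, and a smooth map $b\colon\R^{2n}\to[-2,2]^N$,
\end{itemize}
which satisfy the two conditions below.
\begin{enumerate}
\item For every $s\in\R$, the function $Q+s\Phi$ generates a symplectomorphism of $\R^{2n}$.
\item In each case of \eqref{cases}, there is a locally finite cycle $Z$ over $R$, homologous to $V_\eps$ within bounded distance of $V_\eps$, such that for all $y\in Z$ and $z\in\R^{2n}$,
\[
\eps Q\leq1\text{ on }y+[-2,2]^N,\qquad \eps\big(\Phi(z,y+b(z))-k\nu\big)\leq C.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Divide the indices $l=1,\dots,N$ into $k$ consecutive blocks of five. The indices in a block have \emph{types} $0,\dots,4$, in order. Write $y^{(i)}\in\R^5$ for the $i$-th block of $y$. Let $V_\eps$ be spanned by the coordinates with type in $I_\eps$. Put $r(l)=1$ if $l$ has type $0$, and $r(l)=2$ otherwise. Let $l'$ be the last index before $l$ with $r(l')=r(l)$; if there is none, put $y_{l'}=0$.

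\emph{Step 1: the quadratic form and the cycles.} Define
\[
Q(y)=\sum_l\alpha_l(y_l-y_{l'})^2,\qquad
\alpha_l=-\tfrac12\,\eps\,\kappa\,\theta^{2l}\quad\text{if the type of $l$ is in }I_\eps,
\]
where $1/\theta$ and $1/\kappa$ are positive integers. In the coordinates $\theta^ly_l$, the form $Q/\kappa$ tends to a non-degenerate diagonal form as $\theta\to0$. We can thus fix $\theta$ so that $\eps Q$ is negative definite on $V_\eps$ for both signs.

Let $Z$ be the preimage in $\R^N$ of the $k$-th Cartesian power of the cycle from Lemma \ref{star}. It is homologous to $V_\eps$ within bounded distance of $V_\eps$, and
\begin{equation}\label{onZ}
\eps\Big(\sum_iG(y^{(i)})-k\nu\Big)\leq0\qquad(y\in Z).
\end{equation}
The form $\eps Q$ is bounded above on $Z+[-2,2]^N$. Fix $\kappa$ so small that this bound is at most $1$ in all four cases.

\emph{Step 2: the symplectomorphism.} We use a broken-trajectory generating function, as in \cite{Cha}. Put $v_l(x)=h_j(x_1,x_2)$ if $l$ has type $j\geq1$, and $v_l=0$ if $l$ has type $0$. For $d\in\R^N$, let $x^l=x+\sum_{m\leq l}d_me_{r(m)}$, and consider
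\[
T(x,\Xi,d)=\sum_l\big(s\,v_l(x^l)+\alpha_ld_l^2+\Xi_{r(l)}d_l\big).
\]
With $\xi=\Xi+\partial_xT$ and $\xi^l=\xi-s\sum_{m\leq l}\nabla v_m(x^m)$, we find
\[
\partial_{d_l}T=2\alpha_ld_l+\xi^{l-1}_{r(l)},\qquad \Xi=\xi^N,\qquad x+\partial_\Xi T=x^N.
\]
In the variables $(x,\xi,d)$, the system $\partial_dT=0$ is triangular in $d$ with non-zero diagonal. So $T$ generates the composition, for $l=1,\dots,N$, of the shear $x_{r(l)}\mapsto x_{r(l)}-\xi_{r(l)}/2\alpha_l$ followed by the shear $\xi\mapsto\xi-s\nabla v_l(x)$.

Adding $\sum_l\Xi_{r(l)}^2/4\alpha_l$ to $T$ composes this map with one more shear and completes the squares. Now make the fiberwise change of variables
\[
d_l+\Xi_{r(l)}/2\alpha_l=y_l-y_{l'}.
\]
Then $x^l_{r(l)}=y_l+\psi_l(z)$, where
\[
\psi_l(z)=x_{r(l)}-\Xi_{r(l)}\sum_{m\leq l,\ r(m)=r(l)}\frac1{2\alpha_m}
\]
is a linear form in $x_1,x_2,\Xi_1,\Xi_2$ with integer coefficients. The generating function becomes $Q+s\Phi$ with
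\[
\Phi(z,y)=\sum_{i=1}^kG\big((y+\psi(z))^{(i)}\big).
\]
This proves the first condition.

\emph{Step 3: removing the dependence on $z$.} Any five of the $\psi_l$ define a map $T^4\to T^5$, whose image is closed and has measure zero. So for generic $o_1,\dots,o_N\in\R/\Z$, no $z$ satisfies five of the congruences $\psi_l(z)\equiv o_l$. By compactness there are open arcs $W_l\ni o_l$ in $\R/\Z$ such that, for every $z$, at most four indices satisfy $\psi_l(z)\in W_l$.

Choose smooth functions $\chi_l\colon\R\to\R$, with $|\chi_l(t)-t|\leq2$, which take integer values outside the preimage of $W_l$. Put $b_l=\chi_l\circ\psi_l-\psi_l$. Since $G$ is periodic, all but at most four summands of $\Phi(z,y+b(z))$ equal $G(y^{(i)})$. Together with \eqref{onZ}, this proves the second condition with $C=4(\max G-\min G)$.
\end{proof}

\subsection{Locality}

The next lemma is a version of the localization of Floer homology; compare \cite{Oh96,Oh13}. It is the only place where we examine Floer trajectories in a general $M$.

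\begin{lemma}\label{locality}
Let $B\subset M$ be a closed Darboux ball and let $\Lambda>0$. There is $\delta>0$ with the following property. Let $H$ be supported in the interior of $B$, with $\|H\|_{C^2}\leq\Lambda$ and $\|H\|_{C^1}\leq\delta$. Suppose that $S$ generates $\phi_H$ in the Darboux chart, is quadratic at infinity, and equals its quadratic part $Q$ when $z$ is outside a compact subset of the interior of $B$. Extend $S$ by $Q$ to $M\times\R^N$. Then, for every $R$,
\[
c_R(H)\leq c_R(S),\qquad c_R(\ol H)\leq c_R(-S).
\]
\end{lemma}

\begin{proof}
By the relative Weinstein theorem, the identification \eqref{chart} near the diagonal of $B$ extends to one between a neighborhood $\mathcal U$ of the diagonal in $\ol M\times M$ and a neighborhood of the zero section in $T^*M$. After a fixed reparametrization, assume that $H$ vanishes near $t=0,1$. Cut off the Hamiltonian
\[
K_t(w,w')=\tfrac12H_{(1-t)/2}(w)+\tfrac12H_{(1+t)/2}(w')
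\]
near the boundary of $\mathcal U$, and regard it as a Hamiltonian on $T^*M$. For small $\delta$, it takes the zero section to the graph of $\phi_H$, which is generated by $S$. The normalizations agree, since $S$ and the action both vanish on the part of the graph outside $B$. By Theorem \ref{comparison}, the first inequality reduces to $c_R(H)\leq\ell_R(K)$. Both sides are continuous, so we may perturb $H$ to be non-degenerate.

Fix a compatible almost complex structure $J_0$, and a number $\hbar>0$ smaller than the area of every non-constant $J_0$-sphere. Use a generic $J$ close to $J_0$. Consider Floer cylinders, and the Floer planes whose count is the cycle $e$ representing $[M]$. Call such a solution $u$ \emph{thin} if its energy is at most $\hbar$.

As $\delta\to0$ and $J\to J_0$, the circles $u(s,\cdot)$ of thin solutions have uniformly small diameter. Otherwise, translate in $s$ and pass to a limit. There is too little energy for bubbling, so the limit is a non-constant $J_0$-cylinder of area at most $\hbar$. It extends to a sphere, which is a contradiction.

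Every one-periodic orbit of $H$ is short. With its small capping it has action $O(\delta)$. Let $\mathcal C\subset CF(H;R)$ be the span of these capped orbits. Thin solutions respect small cappings, and solutions respecting small cappings have energy $O(\delta)$. Thus we can write
\[
e=e_0+e',\qquad \partial|_{\mathcal C}=\partial_0+\partial',
\]
where $e_0\in\mathcal C$ and $\partial_0\colon\mathcal C\to\mathcal C$ count the thin solutions. The chain $e'$ and all chains in $\partial'\mathcal C$ have action at most $-\hbar+O(\delta)$.

Folding a thin solution into the pair $\big(u(s,\frac{1-t}2),u(s,\frac{1+t}2)\big)$, and rescaling $s$, gives a Floer strip or half-plane for $K$ near the zero section. Conversely, the strips and half-planes for $K$ have energy $O(\delta)$ by exactness. By the same compactness argument they stay near the zero section, so they unfold to thin solutions. Folding preserves actions and regularity. It carries the orientation convention of $M$ to that of Theorem \ref{comparison}, since both give the Morse complex for a small Morse function. Hence $(\mathcal C,\partial_0)$ is the Floer complex of $K$, and $e_0$ represents its unit.

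Choose $w\in\mathcal C$ such that $e_0+\partial_0w$ has action $\ell_R(K)$. This action is $O(\delta)$. The cycle
\[
e+\partial w=(e_0+\partial_0w)+e'+\partial'w
\]
represents $[M]$, and for small $\delta$ it has the same action. This proves the first inequality.

Exchanging the factors of $\ol M\times M$ and reversing covectors gives a second identification, in which $-S$ generates the graph of $\phi_H^{-1}$. Applying the argument to $-H_{1-t}$, which has the same class and mean as $\ol H$, gives the second inequality.
\end{proof}

\subsection{Proofs for Section \ref{independence}}\label{proof approx}

\begin{prop}\label{key}
Let $F\geq0$ be an autonomous Hamiltonian on $M$ and let $\eta>0$. There is a Hamiltonian $H$ such that each of
\begin{equation}\label{four}
\Delta_\Z(H,F),\qquad\Delta_{\Z[1/p]}(H,0),\qquad\Delta_\Z(0,H),\qquad\Delta_{\F_p}(F,H)
\end{equation}
is at most $\eta$. In particular $d_{\Z[1/p]}(H,0)\leq\eta$ and $d_{\F_p}(H,F)\leq\eta$.
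\end{prop}

\begin{proof}
The last assertion follows from (S4). In Steps 1--3, suppose that $F$ is supported in the interior of a Darboux ball $B$ and that $0\leq F\leq1$. Fix $k$ and take $Q,\Phi,b$ from Lemma \ref{periodic}. For $\lambda>0$ and $s,s'\in[0,1]$, put
\[
S_{s,s'}(z,y)=\lambda Q(y)+\lambda F(z)\big(s\,\Phi(z/\sqrt\lambda,y)-s'k\big).
\]
Constants in $O(\cdot)$ may depend on $F$ and $k$, but not on $\lambda$.

\emph{Step 1: for small $\lambda$, each $S_{s,s'}$ generates a symplectomorphism $\phi_{s,s'}$.} Rescale $z$ by $\sqrt\lambda$ and divide by $\lambda$. This gives
\[
S(z,y)=Q(y)+F(\sqrt\lambda z)\big(s\Phi(z,y)-s'k\big).
\]
On the set $\{\partial_yS=0\}$, the variable $y$ is uniformly bounded. Let $(z_0,y_0)$ be a point of this set, and put $a=sF(\sqrt\lambda z_0)$. Then $(z_0,y_0)$ is also fiberwise critical for $Q+a\Phi$, and the Hessians of $S$ and $Q+a\Phi$ at this point differ by $O(\sqrt\lambda)$.

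Consider the map
\[
(z,y)\longmapsto(x,\ \Xi+\partial_xS,\ \partial_yS).
\]
The corresponding map for $Q+a\Phi$ has invertible derivative at every fiberwise critical point, by Lemma \ref{periodic}(1). The inverse is uniformly bounded, since $a\in[0,1]$, $y$ is bounded and $\Phi$ is periodic. The same therefore holds for $S$ when $\lambda$ is small.

It follows that $\partial_yS$ is transverse to zero, and that $(z,y)\mapsto(x,\xi)$ is a local diffeomorphism from $\{\partial_yS=0\}$ to $\R^{2n}$. This map is proper, since $(x,\xi)-z$ is bounded, and it is one-to-one over points far from the support. So it is a diffeomorphism. The Lagrangian generated by $S$ is thus the graph of a symplectic map. That map is the identity outside a compact set, hence a symplectomorphism.

\emph{Step 2: the Hamiltonians.} Return to the original scale. For $\nu=0,1$, let $H^\nu$ be the Hamiltonian of the path $s\mapsto\phi_{s,\nu s}$, given by \eqref{HJ}. It is supported in $\operatorname{supp}F$. By the uniform bounds of Step 1, it has the form $\lambda\wt H(s,\cdot/\sqrt\lambda)$, where the derivatives of $\wt H$ of order at most two are bounded independently of $\lambda$. Hence $\|H^\nu\|_{C^2}=O(1)$ and $\|H^\nu\|_{C^1}=O(\sqrt\lambda)$, so Lemma \ref{locality} applies for small $\lambda$.

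Let $E$ generate the path $s'\mapsto\phi_{1,s'}\phi_{1,0}^{-1}$. The points $z$ and $(X,\Xi)$ in \eqref{HJ} are at distance $O(\sqrt\lambda)$, so
\begin{equation}\label{E}
E=-\lambda kF+O(\lambda^{3/2})\quad\text{uniformly.}
\end{equation}
The family $\phi_{s,s'}$ shows that $H^1$ and $E\#H^0$ generate paths that are homotopic with fixed ends and with supports in $B$. So they have the same class and the same mean.

\emph{Step 3: the estimates.} Fix a case of \eqref{cases}, with cycle $Z$. Let $\varrho\colon M\to[0,1]$ be smooth, supported in $B$ and equal to $1$ on $\operatorname{supp}F$. Consider the image of $M\times Z$ under
\[
(z,y)\longmapsto\big(z,\ y+\varrho(z)\,b(z/\sqrt\lambda)\big).
\]
This cycle is homologous to $M\times V_\eps$ within bounded distance of $M\times V_\eps$, where $\eps S_{1,\nu}$ tends to $-\infty$ at infinity. So it represents the generator that defines $c_R(\eps S_{1,\nu})$. By Lemma \ref{periodic}(2) and $0\leq F\leq1$, we have $\eps S_{1,\nu}\leq\lambda(1+C)$ on it.

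Lemma \ref{locality} now shows that each of
\[
c_\Z(H^1),\qquad c_{\Z[1/p]}(H^0),\qquad c_\Z(\ol{H^0}),\qquad c_{\F_p}(\ol{H^1})
\]
is at most $\lambda(1+C)$. By \eqref{E}, the four quantities \eqref{four} for the pair $(H^0,\lambda kF)$ are at most $\lambda(1+C)+O(\lambda^{3/2})$.

Take $\lambda=1/(km)$ with $m$ a large integer, and put $H=(H^0)^{\#m}$. Since $(F/m)^{\#m}=F$, it follows from \eqref{Delta} that the four quantities for $(H,F)$ are at most
\[
\frac{1+C}{k}+O(m^{-1/2}).
\]
The constant $C$ does not depend on $k$. Choosing first $k$ and then $m$ large proves the proposition in the local case.

\emph{Step 4: general $F$.} Write $F=F_1+\dots+F_r$, where each $F_j\geq0$ is supported in the interior of a Darboux ball. As $m\to\infty$,
\[
(F_1/m)\#\cdots\#(F_r/m)=F/m+O(m^{-2})\quad\text{uniformly.}
\]
By \eqref{Delta}, the $m$-th power of the left side is at $d_\Z$-distance $O(1/m)$ from $F$. Fix $m$ so that this distance is at most $\eta/2$ and all $F_j/m\leq1$. Apply the local case to each of the $rm$ factors, with error $\eta/(2rm)$, and compose the results. The errors add by \eqref{Delta}.
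\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
Let $\mathcal S_p$ be the set of Hamiltonians $F$ such that, for every $\eta>0$, some $H$ satisfies $d_{\Z[1/p]}(H,0)\leq\eta$ and $d_{\F_p}(H,F)\leq\eta$. By \eqref{Delta}, this set is closed under products, inverses and $d_\Z$-limits. It contains the non-negative autonomous Hamiltonians by Proposition \ref{key}. Hence it contains all constants, and so all autonomous Hamiltonians. Dividing time into short intervals shows that it contains every Hamiltonian.

Adding a target if necessary, we may assume that $p_1=0$. For $i\geq2$, choose $H_i$ which is $\eta/r$-close to $\ol{F_1}\#F_i$ over $\F_{p_i}$ and $\eta/r$-close to $0$ over $\Z[1/p_i]$. By (S4) and \eqref{Delta}, the Hamiltonian $H=F_1\#H_2\#\cdots\#H_r$ is as required.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We first pass from Hamiltonians to their time-one maps.

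\begin{lemma}\label{loops}
If $H_*(M;\Z)$ has no $p$-torsion, then every Hamiltonian $H$ satisfies
\[
\gamma_\Z(\phi_H)\geq-c_{\F_p}(H)-c_\Q(\ol H).
\]
\end{lemma}

\begin{proof}
Any Hamiltonian with time-one map $\phi_H$ has the form $\Gamma\#H$ with $\phi_\Gamma=\id$. An integral homology class that vanishes over $\Q$ has finite order prime to $p$, so it vanishes over $\F_p$. By (S5) and (S2),
\[
c_\Q(\Gamma)\geq c_{\F_p}(\Gamma)\geq-c_{\F_p}(\ol\Gamma).
\]
Using (S4) and (S2), we conclude that
\begin{align*}
\gamma_\Z(\Gamma\#H)&\geq c_\Q(\Gamma\#H)+c_{\F_p}(\ol H\#\ol\Gamma)\\
&\geq c_\Q(\Gamma)-c_\Q(\ol H)+c_{\F_p}(\ol\Gamma)-c_{\F_p}(H)
\ \geq\ -c_\Q(\ol H)-c_{\F_p}(H).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose distinct primes $p_1,p_2,\dots$ that do not divide the order of the torsion subgroup of $H_*(M;\Z)$. Let $H_i$ be given by Proposition \ref{key} for the prime $p_i$, the constant function $F=1$ and the error $\eta_i=2^{-i-2}$. Thus $\sum\eta_i=\frac14$. Define
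\[
\Psi(m)=\phi_{H_1}^{m_1}\phi_{H_2}^{m_2}\cdots.
\]
Put $d=m'-m$. Then $\Psi(m)^{-1}\Psi(m')$ is generated by a product $K$ of conjugates of the $H_i^{\#d_i}$. Since $p_j$ is invertible in $\Q$ and in $\F_{p_i}$ for $j\neq i$, we get
\[
c_\Q(K),\ c_\Q(\ol K)\leq\tfrac14\|d\|,\qquad
c_{\F_{p_i}}(K)\leq d_i+\tfrac14\|d\|,\qquad
c_{\F_{p_i}}(\ol K)\leq-d_i+\tfrac14\|d\|.
\]
Lemma \ref{loops}, applied to $K$ and to $\ol K$, gives $\gamma_\Z(\phi_K)\geq|d_i|-\frac12\|d\|$ for every $i$. This is the lower bound.

In any ring $\Z_{(p)}$, all but at most one of the $p_i$ are invertible. For the remaining index we use $c_\Z(H_i)\leq1+\eta_i$ and $c_\Z(\ol{H_i})\leq\eta_i$. So $c_{\Z_{(p)}}(K)$ and $c_{\Z_{(p)}}(\ol K)$ are at most $\frac54\|d\|$. The upper bound follows from \eqref{localize}.

Finally, the Hofer norm of $\phi_K$ is at least $\gamma_\Z(\phi_K)$ and at most $\sum_i|d_i|\,\|\phi_{H_i}\|_{\mathrm{Hofer}}$. This proves the assertion about $\Z^r$.
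\end{proof}

\subsection{Proofs for Section \ref{projective}}

We recall two facts about $\C P^n$ over a field $\F_p$. First, $\gamma_{\F_p}(H)\leq1$ for every $H$ \cite{EP}. Consequently $\zeta_p$ is a homogeneous quasimorphism, and
\[
\zeta_p\leq c_{\F_p}\leq\zeta_p+1.
\]
Second, the boundary depth is at most the spectral norm \cite{KiS}. So every boundary in $CF(H;\F_p)$ has a primitive whose action is higher by at most $1$.

\begin{proof}[Proof of Theorem \ref{CPn}]
The group $QH_*(\C P^n;\Z)$ is $\Z$ in each even degree and zero in odd degrees. The class in (S5) is therefore a monomial up to sign, and $c_R(\Gamma)$ does not depend on $R$ when $\phi_\Gamma=\id$. Loops are central in $\wt\Ham$, so $\zeta_p(H)-\zeta_{p'}(H)$ depends only on $\phi_H$. Theorem \ref{approx}, with constant targets, shows that
\begin{equation}\label{dense}
H\longmapsto(\zeta_{p_1}(H),\dots,\zeta_{p_r}(H))\quad\text{has dense image in }\R^r
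\end{equation}
for any distinct $p_1,\dots,p_r$. This proves part 3.

Next we claim that
\begin{equation}\label{power}
c_{\F_p}\leq c_{\Z/p^e}\leq c_{\F_p}+e-1.
\end{equation}
The first inequality is (S4). For the second, let $H$ be non-degenerate. Suppose that $z$ is an integral chain of action at most $\tau$, whose reduction modulo $p$ represents $[M]$, and that $\partial z=p^jy$ with $j\geq1$. Then $y$ is a cycle of odd degree, so it is a boundary modulo $p$. Choose an integral chain $w$ of action at most $\tau+1$ with $\partial w\equiv y$ modulo $p$. Then $z-p^jw$ is a cycle modulo $p^{j+1}$ with the same reduction modulo $p$. Starting with $\tau=c_{\F_p}(H)$, after $e-1$ steps we obtain a cycle modulo $p^e$ that represents a unit multiple of $[M]$. This proves \eqref{power}.

By (S4) and \eqref{power}, $\gamma_R$ is bounded for algebras over $\Q$ or $\Z/p^e$. Suppose that $R$ is not such an algebra. If all its prime ideals met $\Z$ in $(0)$, it would be a $\Q$-algebra. If they all met $\Z$ in $(p)$, then $p$ would be nilpotent. So $R$ maps to fields of two different characteristics $p$ and $p'$. Then
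\[
\gamma_R(H)\geq c_{\F_p}(H)+c_{\F_{p'}}(\ol H)\geq\zeta_p(H)-\zeta_{p'}(H).
\]
The right side depends only on $\phi_H$ and is unbounded by \eqref{dense}. This proves part 1.

If $m=\prod_{i=1}^rp_i^{e_i}$, then $c_{\Z/m}=\max_ic_{\Z/p_i^{e_i}}$. By \eqref{power},
\[
\gamma_{\Z/m}(H)=\max_i\zeta_{p_i}(H)-\min_i\zeta_{p_i}(H)+O(1).
\]
Since the $\zeta_{p_i}$ are quasimorphisms, they define a quasi-isometric embedding of $\Ham(\C P^n)$ into $\R^r/\R(1,\dots,1)$. Its image is dense by \eqref{dense}, which proves part 2.
\end{proof}

\subsection{Proof of Theorem \ref{sphere}}

Let $L\subset S^2$ be the equator, with the spin structure for which the two hemispheres cancel in the Floer differential. We use its integral Floer theory as developed in \cite{LZ}, identifying cappings of equal Maslov index. If $L'=\phi_H(L)$ is transverse to $L$, the complex $CF_*(H:L)$ has finite rank in each degree, and its homology is $\Z$ in each degree. Up to overall shifts, this filtered complex depends only on $L'$.

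Let $\ell_{R,d}(H)$ be the least action of a cycle representing a generator of the degree $d$ homology over $R$. These numbers are Hofer-continuous. The unit has degree $1$. Recapping, duality and the triangle inequality give
\begin{equation}\label{equator}
\ell_{R,d+2}=\ell_{R,d}+\tfrac12,\qquad
\ell_{\Q,0}(H)=-\ell_{\Q,1}(\ol H),\qquad
\ell_{\Q,1}(H)+\ell_{\Q,1}(\ol H)\geq0.
\end{equation}

\begin{prop}\label{curves}
We have $\ell_{\Z,d}=\ell_{\Q,d}$ for all $d$.
\end{prop}

The proof removes bigons one at a time, as Khanevsky \cite{Kh} does for Hofer estimates. To make a bigon small first, we use a combinatorial analogue of curve shortening.

\begin{proof}
Put $D(L')=\max_d(\ell_{\Z,d}-\ell_{\Q,d})\geq0$. We prove that $D(L')=0$ by induction on the number $v$ of intersection points of $L$ and $L'$. If $v=2$, there is one generator in each degree, and the claim is clear.

Suppose that $v>2$. The curves cut the sphere into $v+2$ discs, called faces. For a face $P$, let $a(P)$ be its area and put
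\[
e(P)=1-\tfrac14\#\{\text{corners of }P\}.
\]
Choose a metric in which the two curves are geodesics meeting orthogonally. By Gauss--Bonnet, $2\pi e(P)$ is the total curvature of $P$. It follows that $e$ sums to $1$ over either side of either curve. It also follows that a strip which covers each face $P$ with multiplicity $n_P$ has Maslov index $2\sum n_Pe(P)$.

Bigons have $e=\frac12$, and all other faces have $e\leq0$. Both kinds occur, because $\sum e(P)=2$ and $v>2$. Let $u_0$ be twice the least area of a bigon. The numbers $a(P)-u_0e(P)$ are non-negative, are not all zero, and sum to $1-2u_0$. So $u_0<\frac12$. For $0\leq u<u_0$, choose an area form giving the faces the areas
\[
a_u(P)=\frac{a(P)-u\,e(P)}{1-2u}>0.
\]
The total area is $1$, and both curves still bisect it. By Moser's theorem we may regard the result as the standard sphere with the equator $L$ and a new curve $L'_u$.

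The Floer differential counts immersed bigons, so it does not depend on $u$. Two generators of the same degree are joined by a strip of Maslov index zero. Their action difference is therefore
\[
\sum n_Pa_u(P)=\frac1{1-2u}\sum n_Pa(P).
\]
Hence $D(L'_u)=D(L')/(1-2u)\geq D(L')$.

As $u\to u_0$, the area of some bigon tends to zero. Push $L'_u$ across this bigon, and keep the areas of its two sides equal by pushing another arc into a large face on the opposite side. Such a face exists, since each side has area $\frac12$ and contains at most $v+2$ faces. This is a Hamiltonian isotopy that removes two intersection points. Its Hofer length is at most the area swept out, which tends to zero. By induction and Hofer continuity, $D(L'_u)\to0$. Thus $D(L')=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sphere}]
By continuity we may assume that $H$ is non-degenerate and that $\phi_H(L)$ is transverse to $L$. The module structure of \cite{LZ} gives an integral chain map
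\[
CF_*(\ol H)\to CF_{*-1}(\ol H:L),
\]
which raises action by an arbitrarily small amount and induces $a\mapsto a\bullet[L]$. The point class is invertible in $QH_*(S^2;\Z)$. So this map is an isomorphism $\Z\to\Z$ on homology in degree $0$.

The complexes for $\ol H$ are dual to those for $H$, with actions negated, and all the homology groups are free. The transpose is therefore a chain map $CF_*(H:L)\to CF_*(H)$ with the same action estimate, which is an isomorphism on homology in degree $2$. By Proposition \ref{curves} and \eqref{equator},
\[
c_\Z(H)\leq\ell_{\Z,2}(H)=\ell_{\Q,2}(H)=\tfrac12-\ell_{\Q,1}(\ol H).
\]
Adding the same inequality for $\ol H$ and using \eqref{equator} gives $\gamma_\Z(H)\leq1$.
\end{proof}

\section{Discussions}

\subsection{General closed manifolds}\label{general}

One would like Theorems \ref{main} and \ref{approx} for all closed symplectic manifolds of dimension at least four, which would prove the Hofer diameter conjecture in full. Semipositivity enters our proofs only through (S1)--(S5), \eqref{localize} and Lemma \ref{locality}. Bai and Xu \cite{BX} have recently constructed integral Floer theory, with products and spectral invariants, on all closed symplectic manifolds. Lemma \ref{locality} concerns energies too small for sphere bubbling, so we expect it and (S5) to hold in their framework. We have not verified this, and we do not claim the general case.

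\subsection{Question of Hingston}

The symplectic version of Hingston's question asks whether a multiple of $[M]$ can have a smaller spectral invariant than $[M]$. It was answered positively for $\C P^n$, $n\geq2$, in \cite{KaS}. Proposition \ref{key} gives a positive answer for every $M$ in Theorem \ref{main} and every prime $p$. Indeed, take $F=1$. Then $c_\Z(H,m[M])\geq c_{\F_p}(H)\geq1-\eta$ whenever $p\nmid m$. On the other hand, the argument for \eqref{localize} shows that $c_\Z(H,p^j[M])\leq2\eta$ for large $j$.

\subsection{The two-sphere}

Theorem \ref{sphere} shows that the spectral norms of $S^2$ over all rings agree up to a bounded error. We do not know whether they are equal, and we do not expect the constant $1$ to be optimal.

\end{document}
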